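\documentclass[pre,10pt,a4paper,nofootinbib]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\si}{\sigma}

\begin{document}

\title{Ultrametricity and Overlap Equivalence in Short-Range Spin Glasses:\\
The Edwards-Anderson Model in a Random Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the overlaps of the nearest-neighbor Edwards-Anderson model in
a Gaussian random field are ultrametric, in every fixed dimension $d\ge2$, at
every positive temperature and for every nonzero field strength. Overlaps are
measured in a large window after the infinite volume limit. We do not perturb
the Hamiltonian, average over its parameters, or assume anything about the
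number of states. We also prove the full Ghirlanda-Guerra identities, show
that every generalized overlap is a function of the ordinary one, and show
that the overlap distribution $P(q)$ is the same in all translation covariant
metastates. Thus either $P(q)$ is a single delta function, or replica symmetry
is broken in the hierarchical way found in mean field theory. We do not decide
which case occurs. The proof rests on a continuation property of Ising
partition functions, which extends an identity for one spin to all
observables.
\end{abstract}

\maketitle

\section{Introduction}

Parisi's solution of the Sherrington-Kirkpatrick (SK) model predicts that the
overlaps of equilibrium configurations are ultrametric, and that a single
function $P(q)$ fixes their whole joint law \cite{MPV}. How much of this
survives on a finite dimensional lattice has been debated for decades.

Marinari, Parisi, Ricci-Tersenghi, Ruiz-Lorenzo and Zuliani \cite{MPRRZ} gave
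a precise form to the question. They distinguished three cases for a
short-range spin glass:
\begin{itemize}
\item $P(q)$ is a single delta function.
\item $P(q)$ is nontrivial, but the overlaps are not ultrametric.
\item $P(q)$ is nontrivial and the overlaps are ultrametric, as in mean field
theory.
\end{itemize}
They conjectured that, in a nonzero field, short-range models are
stochastically stable and hence obey the mean field sum rules. They also
discussed the prediction that all definitions of the overlap are equivalent.
Their evidence for the sum rules and for ultrametricity was numerical.

Here we exclude the second case for the Edwards-Anderson (EA) model in a
random field, and we prove the sum rules and the equivalence of overlaps.

The obstacle is the following. Varying the couplings and fields of the model
gives identities that are linear in the site and link overlaps. Ultrametricity
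follows from identities for all functions of the overlap \cite{Pan13}, and
these are usually obtained by adding multi-spin interactions. The linear
identities alone cannot suffice. They are inherited by a union of two
noninteracting spin glasses, which is not ultrametric when both have a
nontrivial $P(q)$. A proof for the EA model must therefore use the way in
which the lattice is connected.

We do this in two steps. First we show that, in a sample with a suitable
pattern of decoupled sites, an identity for one spin forces the same identity
for every observable. Then we show that such a pattern can be put into a
Gaussian sample with an arbitrarily small effect on the expectations that
matter.

Section \ref{S-RES} states the results and compares them with earlier work.
Section \ref{S-PRE} collects some facts about metastates. Sections
\ref{S-ALG} and \ref{S-DIL} contain the two steps above, and section
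\ref{S-CON} derives the consequences.

\section{The Model and the Replica Predictions\label{S-RES}}

\subsection{Metastates and Overlaps}

We take Ising spins on $\Z^d$, $d\ge2$, with Hamiltonian
\begin{equation}
{\cal H}=-\sum_{\{x,y\}}J_{xy}\si_x\si_y-\sum_x h_x\si_x ,
\label{HAM}
\end{equation}
where the first sum is over nearest neighbors. The $J_{xy}$ and $h_x$ are
independent centered Gaussian variables, with variances $1$ and $r^2>0$. The
inverse temperature $\beta\in(0,\infty)$ is arbitrary.

Let the index $i$ run over sites and edges. We put $s_x(\si)=\si_x$,
$s_{xy}(\si)=\si_x\si_y$ and $\xi=(\beta h,\beta J)$, so that
$-\beta{\cal H}=\sum_i\xi_is_i$. For a finite set $F$ of indices and
$u\in\R^F$ we write $u\cdot s=\sum_{i\in F}u_is_i$. For a probability measure
$\Gamma$ on spin configurations, $\Gamma^F$ is the probability measure
proportional to $e^{-\xi_F\cdot s}\Gamma$.

By a \emph{metastate} \cite{AW,NS} we mean a joint law $\PP$ of
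$(\xi,\Gamma)$ with the following properties.
\begin{itemize}
\item[(M1)] $\xi$ has the law above, and $\Gamma$ is almost surely a Gibbs
state for $\xi$.
\item[(M2)] $\PP$ is translation invariant.
\item[(M3)] For every finite $F$, the pair $(\xi_{F^c},\Gamma^F)$ is
independent of $\xi_F$.
\end{itemize}
Property (M3) is the usual covariance under local changes of the disorder.
Consider the joint law of the disorder and the Gibbs measure on a torus of
side $L$. It has weak limit points as $L\to\infty$, and each of them is a
metastate. Indeed (M2), (M3) and the local Gibbs equations hold on large tori,
and they pass to weak limits.

Given $(\xi,\Gamma)$, the replicas $\si^1,\si^2,\dots$ are independent samples
from $\Gamma$. The symbol $\E$ denotes the average over all the randomness. A
function is \emph{local} if it depends on finitely many coordinates. For a
bounded local $A(\xi,\si)$, with translates $A_x$, the associated overlap is
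\begin{equation}
q^A_{ab}=\lim_{\Lambda}\frac1{|\Lambda|}\sum_{x\in\Lambda}
A_x(\xi,\si^a)\,A_x(\xi,\si^b).
\label{OVER}
\end{equation}
The limit is along centered cubes, and it exists almost surely by the ergodic
theorem. The choice $A=\si_0$ gives the ordinary overlap $q_{ab}$, and the
choices $A=\si_0\si_{e_j}$ give the link overlaps. We call $P$ the law of
$q_{12}$. This order of limits, first the volume and then the window, is the
one proposed in section VII of \cite{MPRRZ} for comparing replica theory with
the metastate formalism.

A bounded Borel function of $(\xi,\si^1,\dots,\si^n)$ is \emph{macroscopic}
if it is unchanged by translations and by changes of finitely many
coordinates. The upper limit $\overline G$ of the spatial averages of a
bounded local $G$ is macroscopic, and so are functions of the overlaps
(\ref{OVER}) defined in this way. Every bounded function $g$ that is almost
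surely translation invariant has a macroscopic version. To see this, take
local $G_k\to g$ in $L^1$. By the ergodic theorem $\overline{G_k}\to g$ in
$L^1$, and we take a truncated upper limit along a subsequence.

\subsection{The Main Results}

For a function $G(\xi,\si,\tau)$ we write $G_{ab}=G(\xi,\si^a,\si^b)$.

\begin{theorem}\label{T-MAIN}
Let $d\ge2$, $0<\beta<\infty$ and $r>0$. In every metastate the following
hold.
\begin{itemize}
\item[(a)] \emph{Ghirlanda-Guerra identities.} For $n\ge2$, every macroscopic
function $f$ of $n$ replicas and every bounded Borel $G$,
\begin{equation}
\E[f\,G_{1,n+1}]=\frac1n\,\E[f]\,\E[G_{12}]
+\frac1n\sum_{a=2}^n\E[f\,G_{1a}].
\label{GG}
\end{equation}
\item[(b)] \emph{Ultrametricity.} Almost surely $q_{12}\ge0$ and
$q_{23}\ge\min(q_{12},q_{13})$. The array $(q_{ab})_{a\ne b}$ has the law of
the overlaps of the Ruelle cascade with overlap distribution $P$.
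\item[(c)] \emph{Overlap equivalence.} Every macroscopic function of two
replicas that is symmetric under their exchange is almost surely a function of
$q_{12}$. In particular, for each bounded local $A$ there is a deterministic
nondecreasing $\varphi_A$ with $q^A_{12}=\varphi_A(q_{12})$ almost surely.
\item[(d)] \emph{Thermodynamic limit.} The law of $(\xi,\si^1,\si^2)$, and
hence $P$, does not depend on the metastate. Let $q^\Lambda_{ab}$ be the
overlap in the window $\Lambda$, and let $\E_L$ refer to the torus of side
$L$. For every Lipschitz function $\Phi$ of finitely many overlaps,
\begin{equation}
\lim_{\Lambda}\ \limsup_{L\to\infty}
\big|\E_L\Phi(q^\Lambda)-\E\,\Phi(q)\big|=0 .
\label{LIM}
\end{equation}
\end{itemize}
\end{theorem}

The cases $n=2$ and $n=3$ of (\ref{GG}) give, for bounded $\psi$ and $\chi$,
\begin{align}
\E[\psi(q_{12})\chi(q_{13})]
&=\tfrac12P(\psi)P(\chi)+\tfrac12P(\psi\chi),\\
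\E[\psi(q_{12})\chi(q_{34})]
&=\tfrac23P(\psi)P(\chi)+\tfrac13P(\psi\chi).
\end{align}
These are the sum rules of \cite{MPRRZ}. The second shows that the probability
of $\{q_{12}\in I\}$ under $\Gamma\otimes\Gamma$ has variance
$\frac13P(I)(1-P(I))$.

All four parts follow from one statement: a single spin of the second replica
is enough to separate macroscopic properties of pairs.

\begin{theorem}\label{T-SEP}
Let $\PP,\PP'$ be metastates, and let $g,g'$ be macroscopic functions of two
replicas. Define a signed measure on triples $(\xi,\si,\tau)$ by
\begin{equation}
\nu(G)=\E[g\,G_{12}]-\E'[g'\,G_{12}].
\label{NU}
\end{equation}
Suppose that
\begin{equation}
\nu(U)=\nu(U\tau_0)=0\qquad\text{for all bounded Borel }U(\xi,\si).
\label{HYP}
\end{equation}
Then $\nu=0$.
\end{theorem}

Ultrametricity does not depend on the disorder being Gaussian or symmetric.

\begin{theorem}\label{T-GEN}
Let the couplings and fields be independent. Suppose that the couplings have
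one common density, that the fields have another, and that both densities are
continuous and strictly positive. Then in every metastate each $q^A$ is
ultrametric.
\end{theorem}

This covers a uniform field with an arbitrarily small Gaussian component.

\subsection{A Comparison with Earlier Rigorous Results}

Identities of the type (\ref{GG}) go back to Guerra, Aizenman and Contucci,
and Ghirlanda and Guerra \cite{Gue,AC,GG}. For the unperturbed EA model,
Contucci and Giardin\`a \cite{CG} and Chatterjee \cite{Cha} obtained the case
that is linear in the link overlap. Arguin and Damron \cite{AD} proved the
corresponding stochastic stability in the metastate. Overlap equivalence was
proposed as a principle by Parisi and Ricci-Tersenghi \cite{PRT}, and it was
tested numerically in \cite{CGGV}.

The closest results on ultrametricity are the following.
\begin{itemize}
\item Contucci, Mingione and Starr \cite{CMS} proved it for the link overlap
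after adding generic perturbations to the Hamiltonian. Such perturbations
leave the free energy density unchanged, but they may change the law of the
overlaps.
\item Read \cite{Read} proved it for metastates of short-range mixed $p$-spin
models, assuming that the overlap takes finitely many values (see also
\cite{ANS}). He left the general case for future work.
\item Aronow, Lopatto, Marinari and Parisi \cite{ALMP} studied the model
(\ref{HAM}) as $d\to\infty$. They showed that the overlaps of windows, of
diameter limited by a $d$-dependent scale, converge to the cascade of the SK
model. This identifies the limiting distribution, which we do not do. It does
not concern arbitrarily large windows at fixed $d$.
\end{itemize}
Theorem \ref{T-MAIN} is exact at fixed $d$, and it needs neither a
perturbation nor a hypothesis on $P$.

The preprint \cite{IS} claims that the overlap of this model is self-averaging
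for almost all parameters. Its argument exchanges the infinite volume limit
with the limit of a vanishing additional field, and we have not been able to
justify this step. The later work \cite{ALMP} treats the question as open. We
do not use \cite{IS}, and our results are compatible with either answer.

We borrow several ideas. The log-concavity of the disorder given a replica
(Lemma \ref{L-ONE}) is used in \cite{AL,ALMP}. A rarely reversed spin in a
strong field (Lemma \ref{L-VAC}) is used in \cite{ALMP} to obtain local
identities. Bounding a generic rank by disjoint paths (Lemma \ref{L-MAT}) is
familiar from network theory \cite{HGB}. The replacement argument in section
\ref{S-DIL} is Lindeberg's, and the comparison of two overlaps in section
\ref{S-CON} is Panchenko's synchronization argument \cite{Pan15}. To our
knowledge the continuation through the whole lattice (Proposition
\ref{P-ALG}) and Theorem \ref{T-SEP} are new.

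\section{Some Properties of Metastates\label{S-PRE}}

\subsection{Fixing Finitely Many Couplings}

For finite $F$ and $u\in\R^F$ we define a law $\PP_{F,u}$ as follows. Sample
$(\xi_{F^c},\Gamma^F)$ from $\PP$, set $\xi_F=u$, and draw the replicas from
the measure proportional to $e^{u\cdot s}\Gamma^F$. By (M3) this is a version
of $\PP$ conditioned on $\xi_F=u$, defined for \emph{every} $u$. It has three
properties.
\begin{itemize}
\item[(R1)] If $F\subset F'$, then $\PP_{F,u}$ is the average of
$\PP_{F',(u,u')}$ over the disorder law of $u'$. This follows from (M3) for
$F'$.
\item[(R2)] If $G$ is a bounded function of $\xi_{F^c}$ and $n$ replicas, then
$\E_{F,u}G$ is smooth in $u$, and
\begin{equation}
\frac{\partial}{\partial u_i}\E_{F,u}G
=\E_{F,u}\Big[G\Big(\sum_{a=1}^ns_i(\si^a)-n\,s_i(\si^{n+1})\Big)\Big].
\label{DER}
\end{equation}
By iteration, its $p$-th derivative in $u_i$ is at most $C_{p,n}\sup|G|$ in
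absolute value.
\item[(R3)] If $f$ is macroscopic, then $\E_{F,u}f=\E f$ for every $u$.
Indeed $\E[f|\xi]$ is translation invariant, hence constant by ergodicity of
the disorder. This gives the equality for almost every $u$, and (R2) extends
it to all $u$.
\end{itemize}

\subsection{A Single Replica}

The following lemma is the only place where we use that the disorder is
centered and Gaussian.

\begin{lemma}\label{L-ONE}
The law of $(\xi,\si^1)$ is ergodic under translations, and it is the same in
all metastates.
\end{lemma}

\begin{proof}
Let $A(\xi,\si)$ be bounded, local and Lipschitz in $\xi$. For a cube
$\Lambda$ let $M_\Lambda=|\Lambda|^{-1}\sum A_x$, where the sum is over the
translates supported in $\Lambda$. Let $\mu_\Lambda$ be the joint law of the
disorder and the spins in $\Lambda$ with free boundary conditions, and let
$Z_\Lambda$ be the partition function.

Put $\tilde\xi_i=\xi_is_i(\si)$. By gauge invariance, under $\mu_\Lambda$ the
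configuration $\si$ is uniform and independent of $\tilde\xi$. The density of
$\tilde\xi$ with respect to the Gaussian law is proportional to
$\exp(\sum_i\tilde\xi_i)/Z_\Lambda(\tilde\xi)$. Since $\log Z_\Lambda$ is
convex, the law of $\tilde\xi$ is strongly log-concave, uniformly in
$\Lambda$.

As a function of $(\tilde\xi,\si)$, the variable $M_\Lambda$ has Euclidean
Lipschitz constant $C|\Lambda|^{-1/2}$ in $\tilde\xi$. It changes by at most
$C|\Lambda|^{-1}$ when one spin is reversed. Gaussian concentration for
strongly log-concave measures and the bounded differences inequality
\cite{Led} give
\begin{equation}
\mu_\Lambda(|M_\Lambda-a_\Lambda|>\epsilon)\le4e^{-c\epsilon^2|\Lambda|},
\qquad a_\Lambda=\mu_\Lambda(M_\Lambda).
\end{equation}

Let $Y$ be the sum of $|\xi_i|$ over the set $\partial\Lambda$ of edges
leaving $\Lambda$. It is independent of the disorder inside $\Lambda$. The
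marginal on $\Lambda$ of any Gibbs state is at most $e^{2Y}$ times the free
Gibbs measure. Hence, in any metastate,
\begin{equation}
\PP(|M_\Lambda-a_\Lambda|>\epsilon)
\le4e^{C|\partial\Lambda|-c\epsilon^2|\Lambda|}\longrightarrow0 .
\end{equation}
The ergodic average of $A$ is thus the constant $\lim a_\Lambda$, which does
not depend on the metastate. Such functions $A$ are dense in $L^1$ and
determine the law, so both claims follow.
\end{proof}

\section{From One Spin to All Observables\label{S-ALG}}

This section is deterministic and concerns a finite graph.

\subsection{Boundary Partition Functions}

Let $B_k=\{x:|x|_1\le k\}$ and $S_k=\{x:|x|_1=k\}$. Every edge joins two
consecutive spheres. We write $N(D)$ for the set of neighbors of a set $D$.

Fix $R>m\ge4d^4$, and let $F$ consist of all the sites and edges in $B_R$. For
$u\in\R^F$ and a function $V$ of the spins in $B_R$ we define
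\begin{equation}
Z_u[V]=\sum_{\si_x:\ x\in B_{R-1}}V(\si)\,e^{u\cdot s(\si)} .
\end{equation}
This is a function of the spins on $S_R$.

Let $\alpha(w,v)$ be a real function of two functions $w,v$ of the spins on
$S_R$, defined when $w$ is strictly positive. We assume that it is continuous
in $w$ and linear in $v$, and that $\alpha(cw,v)=c^{-2}\alpha(w,v)$ for $c>0$.
We put
\begin{equation}
\ell_u(V)=\alpha\big(Z_u[1],Z_u[V]\big).
\end{equation}

A site is \emph{vacant} for $u$ if all $2d$ couplings at that site vanish. A
\emph{segment} of $S_k$ is a subset of $S_k$ of the form
\begin{equation}
\{y,\ y+v,\ \dots,\ y+(\lambda_k-1)v\},\qquad
v=\pm e_i\pm e_j\ \ (i\ne j),\qquad
\lambda_k=\Big\lfloor\frac k{4d^4}\Big\rfloor .
\end{equation}
We call $u$ \emph{good} if all the sites of $B_m$ are vacant and, for
$m<k<R$, every segment of $S_k$ contains a vacant site.

\begin{proposition}\label{P-ALG}
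Suppose that $\ell_u(1)=\ell_u(\si_0)=0$ for all $u\in\R^F$. Then
$\ell_u(V)=0$ for every $V$ and every good $u$.
\end{proposition}

We enlarge step by step the set of spins on which $V$ may depend. For
$D\subset K\subset B_R$ with $D\subset B_{R-1}$, consider the statement
\begin{quote}
$H(K,D)$: \ $\ell_u(V)=0$ whenever $V$ depends only on the spins in $K$ and
all the sites of $D$ are vacant for $u$.
\end{quote}
All the other couplings and all the fields are arbitrary in this statement.
The hypothesis of the proposition is $H(\{0\},\emptyset)$.

\subsection{Two Ways of Advancing}

A vacant site passes the property to all its neighbors at once.

\begin{lemma}\label{L-VAC}
If $H(K,D)$ holds and $y\in(K\cap B_{R-1})\setminus D$, then
$H(K\cup N(y),D\cup\{y\})$ holds.
\end{lemma}

\begin{proof}
Let $D\cup\{y\}$ be vacant for $u$, and put $N'=N(y)\setminus K$. For
$\kappa\in\R^{N'}$ and $t\in\R$ define $u'$ by
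\begin{equation}
u'_y=t,\qquad u'_{yz}=\kappa_z,\qquad u'_z=u_z-\kappa_z\qquad(z\in N'),
\end{equation}
leaving the other coordinates unchanged. The sites of $D$ remain vacant,
because neither $y$ nor any site of $N'$ is in $D$. With
$\kappa\cdot\si=\sum_{z\in N'}\kappa_z\si_z$ we have
\begin{equation}
u'\cdot s=u\cdot s+(t-u_y)\si_y+(\si_y-1)\,\kappa\cdot\si .
\end{equation}
Let $V$ depend on the spins in $K\setminus\{y\}$, and put
$c=(2\cosh u_y)^{-1}$. Summing over $\si_y$ gives
\begin{align}
Z_{u'}[1]&=c\,e^{t}\big(Z_u[1]+e^{-2t}Z_u[e^{-2\kappa\cdot\si}]\big),\\
Z_{u'}\big[V\one_{\{\si_y=-1\}}\big]
&=c\,e^{-t}Z_u\big[Ve^{-2\kappa\cdot\si}\big].
\end{align}
By $H(K,D)$ at $u'$ and the homogeneity of $\alpha$ in each argument,
\begin{equation}
\alpha\Big(Z_u[1]+e^{-2t}Z_u[e^{-2\kappa\cdot\si}],\
Z_u[Ve^{-2\kappa\cdot\si}]\Big)=0 .
\end{equation}
Letting $t\to\infty$ we obtain $\ell_u(Ve^{-2\kappa\cdot\si})=0$. These
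products span all the functions of the spins in $(K\setminus\{y\})\cup N'$.
Finally, $Z_u[\si_yV']=\tanh(u_y)Z_u[V']$ for every $V'$ that does not involve
$\si_y$, so dependence on $\si_y$ is allowed as well.
\end{proof}

A site that is not vacant can pass the property to one neighbor.

\begin{lemma}\label{L-MAT}
Let $k<R$ and $D\subset B_k\subset K\subset B_{k+1}$. Suppose that there is an
injection $\pi:S_{k+1}\setminus K\to S_k\setminus D$ with $\pi(z)$ adjacent to
$z$. Then $H(K,D)$ implies $H(B_{k+1},D)$.
\end{lemma}

\begin{proof}
Put $t_i=\tanh u_i$. For $V$ depending on the spins in $B_{k+1}$ define
\begin{equation}
M_tV=\sum_{\si_x:\ x\in B_k}V(\si)\prod_i\big(1+t_is_i(\si)\big),
\end{equation}
where the product is over the sites of $B_k$ and the edges touching $B_k$.
This is a function of the spins on $S_{k+1}$. The remaining Boltzmann factors
do not involve $B_k$, so $M_tV=M_tV'$ implies $Z_u[V]=Z_u[V']$.

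Set $t_i=0$ on the edges touching $D$. Restrict $M_t$ to functions of the
spins in $K$. Its matrix entries are polynomials in the remaining $t_i$.
Evaluate them at the point where $t_i=1$ on the edges $\{z,\pi(z)\}$ and
$t_i=0$ elsewhere. Writing $\si_X=\prod_{x\in X}\si_x$, we get
\begin{equation}
M_t\big(\si_X\,\si_{\pi(Y)}\big)=2^{|B_k|}\,\si_X\,\si_Y ,\qquad
X\subset S_{k+1}\cap K,\quad Y\subset S_{k+1}\setminus K .
\end{equation}
The restricted map is surjective at this point. One of its maximal minors is
therefore a nonzero polynomial. So the map is surjective for a dense subset of
the $u$ that make $D$ vacant.

For such $u$, and any $V$ on $B_{k+1}$, there is a $V'$ on $K$ with
$Z_u[V']=Z_u[V]$. Hence $\ell_u(V)=0$. For fixed $V$ the function $\ell_u(V)$
is continuous in $u$, which removes the restriction to the dense subset.
\end{proof}

\subsection{A Matching Between Consecutive Spheres}

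Since $S_{k+1}$ is larger than $S_k$, Lemma \ref{L-MAT} cannot be used alone.
A few vacant sites make up the difference.

\begin{lemma}\label{L-HALL}
Let $k\ge4d^4$, and let $D\subset S_k$ meet every segment of $S_k$. Then there
is an injection $\pi:S_{k+1}\setminus N(D)\to S_k\setminus D$ with $\pi(z)$
adjacent to $z$.
\end{lemma}

\begin{proof}
Let $X\subset S_{k+1}\setminus N(D)$, and let $X'$ be the set of its neighbors
in $S_k$. Then $X'\cap D=\emptyset$. By Hall's marriage theorem it suffices to
show that $|X|\le|X'|$.

Put $\theta=\lfloor k/(2d)\rfloor\ge\lambda_k\ge1$ and
$\Sigma(x)=\sum_i(|x_i|-\theta)_+$. On $S_k$ and $S_{k+1}$ we have
$\Sigma\ge k/2$. Each $z\in S_{k+1}$ distributes a unit mass. It sends
$(|z_i|-\theta)_+/\Sigma(z)$ to the neighbor obtained by lowering $|z_i|$ by
one.

A site $y\in S_k$ receives mass in each direction $i$ with $|y_i|\ge\theta$,
from the neighbor obtained by raising $|y_i|$. The amount is
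\begin{equation}
\frac{|y_i|-\theta+1}{\Sigma(y)+1}.
\label{MASS}
\end{equation}
If $|y_i|$ is maximal among the coordinates of $y$, this is at least $1/d$.
Let $b(y)\ge1$ be the number of directions with $|y_i|\ge\theta$. The total
mass received by $y$ is $(\Sigma(y)+b(y))/(\Sigma(y)+1)$. It equals $1$ if
$b(y)=1$, and it is at most $1+2d/k$ in all cases.

Let $M$ be the number of $y\in X'$ with $b(y)\ge2$. For each of them choose
$i$ with $|y_i|$ maximal, and $j\ne i$ with $|y_j|\ge\theta$. Let $y^l$ be
obtained from $y$ by raising $|y_i|$ and lowering $|y_j|$ by $l$. The sites
$y^l$, $0\le l<\lambda_k$, form a segment. One of them is in $D$, and hence
not in $X'$. So there is an $l$ with $y^l\in X'$ and $y^{l+1}\notin X'$.

The site obtained from $y^l$ by raising the modulus of its $i$-th coordinate
is adjacent to $y^{l+1}$. It is therefore not in $X$. By (\ref{MASS}), at
least $1/d$ of the mass received by $y^l$ comes from outside $X$.

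A given site arises as such a $y^l$ from at most $2d^2\lambda_k$ starting
points $y$, since there are at most $2d^2$ directions of segments. Hence at
least $M/(2d^2\lambda_k)$ sites of $X'$ receive mass at least $1/d$ from
outside $X$. All the mass sent by $X$ arrives in $X'$, so
\begin{equation}
|X|\le|X'|+\frac{2d}k\,M-\frac M{2d^3\lambda_k}\le|X'| . \qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-ALG}]
Fix a good $u$. For $k<R$ let $D_k$ be the set of its vacant sites on $S_k$,
and put $D_{<k}=\bigcup_{j<k}D_j$. We prove $H(B_k,D_{<k})$ by induction on
$k\le R$. The case $k=0$ is the hypothesis.

Suppose it holds for some $k<R$. Applying Lemma \ref{L-VAC} to the sites of
$D_k$ in turn gives $H(B_k\cup N(D_k),D_{<k+1})$. If $k\le m$, then $D_k=S_k$
and $B_k\cup N(D_k)=B_{k+1}$. If $k>m$, Lemmas \ref{L-HALL} and \ref{L-MAT}
give $H(B_{k+1},D_{<k+1})$.

Finally we apply $H(B_R,D_{<R})$ to $u$ itself.
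\end{proof}

\section{From Vacant Sites to the Gaussian Model\label{S-DIL}}

A Gaussian sample has no vacant sites. We now create some at a very small
cost, and prove Theorem \ref{T-SEP}.

\subsection{An Atom That Is Hard to Detect}

Let $\gamma$ be the law of $\beta J_{xy}$, and put $p=4d(d+1)$. Constants
$c,C$ below may depend on $d$ and $\gamma$.

\begin{lemma}\label{L-ATOM}
For each $k\ge1$ there is a probability measure $\gamma_k$ on $\R$ with
$\gamma_k(\{0\})=c\,k^{-1/(4d)}$ such that, for every bounded smooth $\Phi$,
\begin{equation}
\Big|\int\Phi\,d\gamma_k-\int\Phi\,d\gamma\Big|
\le C\,k^{-d-1}\sup|\Phi^{(p)}| .
\label{QUAD}
\end{equation}
\end{lemma}

\begin{proof}
Let $Q$ be the polynomial of degree less than $p$ with
$\int_{-1}^1Q(t)f(t)\,dt=f(0)$ for all polynomials $f$ of degree less than
$p$. Choose $c>0$ so that $c|Q|$ is bounded on $[-1,1]$ by the minimum of the
density of $\gamma$ on that interval. With $\epsilon=k^{-1/(4d)}$ put
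\begin{equation}
\gamma_k(dt)=\gamma(dt)+c\big[\epsilon\,\delta_0(dt)
-Q(t/\epsilon)\one_{\{|t|\le\epsilon\}}\,dt\big].
\end{equation}
This measure is nonnegative. The term in brackets is supported on
$[-\epsilon,\epsilon]$, has bounded total variation, and annihilates
polynomials of degree less than $p$. So $\gamma_k$ has total mass one, and
Taylor's formula gives (\ref{QUAD}) because $\epsilon^p=k^{-d-1}$.
\end{proof}

Take $m$, $R$ and $F$ as in section \ref{S-ALG}, and let $F_0$ be the set of
edges touching $B_m$. We compare two product laws for $u\in\R^F$.
\begin{itemize}
\item Under $\rho$, the coordinates in $F_0$ are zero, and all the others have
their original law.
\item The law $\tilde\rho$ is the same, except that for $m<k<R$ the couplings
between $S_k$ and $S_{k+1}$ have law $\gamma_k$.
\end{itemize}
There are at most $Ck^{d-1}$ edges between $S_k$ and $S_{k+1}$. Replacing
their laws one at a time, we obtain for bounded smooth $\Phi$
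\begin{equation}
|\rho(\Phi)-\tilde\rho(\Phi)|
\le C\sum_{k>m}k^{-2}\ \max_i\sup|\partial_i^p\Phi|
\le\frac Cm\,\max_i\sup|\partial_i^p\Phi| .
\label{LIND}
\end{equation}

Under $\tilde\rho$, a site of $S_k$ with $m<k<R$ is vacant with probability at
least $ck^{-1/2}$. Sites on the same sphere share no edge, so these events are
independent for fixed $k$. A sphere contains at most $Ck^{d-1}$ segments.
Therefore
\begin{equation}
\tilde\rho(u\text{ is not good})
\le C\sum_{k>m}k^{d-1}e^{-c\lambda_k/\sqrt k}\le\frac Cm .
\label{BAD}
\end{equation}
The constants in (\ref{LIND}) and (\ref{BAD}) do not depend on $m$ or $R$.

\subsection{The Proof of Theorem \ref{T-SEP}}

Let $\nu_{F,u}$ be given by (\ref{NU}) with $\PP_{F,u}$ and $\PP'_{F,u}$ in
place of $\PP$ and $\PP'$.

\emph{Good samples.} Fix a configuration $\eta$ on $B_R$, and let
$\one_\eta(\si)$ be the indicator that $\si=\eta$ on $B_R$. For functions
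$w>0$ and $v$ of the spins on $S_R$ define
\begin{equation}
\alpha(w,v)=\E\left[\frac{\iint g\;\one_\eta(\si)\,v(\tau)\,
\Gamma^F(d\si)\,\Gamma^F(d\tau)}{\big(\int w\,d\Gamma^F\big)^2}\right]
-\big(\text{the same with }\E',\,g'\big).
\end{equation}
The denominators are at least $(\min w)^2$. So $\alpha$ is continuous in $w$,
and it has all the properties required in section \ref{S-ALG}.

Under $\Gamma^F$ the spins in $B_{R-1}$ are uniform and independent of the
others, because every interaction involving them has been removed. The
functions $g$ and $g'$ depend neither on these spins nor on $\xi_F$. Summing
over them in the second replica and in the normalization, we find for every
$V$ on $B_R$
\begin{equation}
\nu_{F,u}\big(\one_\eta(\si)V(\tau)\big)
=2^{|B_{R-1}|}\,e^{u\cdot s(\eta)}\,\ell_u(V).
\label{LINK}
\end{equation}

Apply (\ref{HYP}) with $U=\phi(\xi_F)\one_\eta(\si)$ and arbitrary bounded
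$\phi$. It shows that the left side of (\ref{LINK}) vanishes for $V=1$ and
$V=\tau_0$, for almost every $u$. By continuity it vanishes for every $u$.
Proposition \ref{P-ALG} now applies. Since $\eta$ is arbitrary,
\begin{equation}
u\text{ good}\quad\Longrightarrow\quad\nu_{F,u}(G)=0
\quad\text{for every $G$ depending only on the variables in }B_R .
\label{GOOD}
\end{equation}
Here $G$ may depend on $\xi_F$, which is fixed to be $u$.

\emph{Restoring the couplings outside $B_m$.} Let $G$ be the real or the
imaginary part of $e^{\mathrm i\,\zeta\cdot\xi}\si_X\tau_Y$, with $X,Y$ finite
and $\zeta$ finitely supported. These functions determine finite signed
measures, so it suffices to prove $\nu(G)=0$.

Fix $m$ and a translate $G_x$. Choose $R>m$ so that $G_x$ depends only on the
variables in $B_R$, and put $\Phi(u)=\nu_{F,u}(G_x)$. By (R2), $\Phi$ and the
derivatives $\partial_i^p\Phi$ are bounded by a constant that depends on $G$,
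$g$ and $g'$, but not on $x$, $m$ or $R$. By (R1),
$\nu_{F_0,0}(G_x)=\rho(\Phi)$. By (\ref{GOOD}), $\Phi$ vanishes at good $u$.
Hence (\ref{LIND}) and (\ref{BAD}) give
\begin{equation}
|\nu_{F_0,0}(G_x)|\le\frac{C'}m\qquad\text{for all }x\in\Z^d,
\label{UNIF}
\end{equation}
with $C'$ independent of $x$ and $m$.

\emph{Restoring the couplings in $B_m$.} Keep $m$ fixed, and average
(\ref{UNIF}) over $x$ in growing cubes. The event that the averages of $G_x$
converge is macroscopic, and it has probability one under $\PP$ and $\PP'$. By
(R3) it also has probability one under $\PP_{F_0,0}$ and $\PP'_{F_0,0}$.
Dominated convergence gives $|\nu_{F_0,0}(\overline G)|\le C'/m$.

The functions $g\overline G$ and $g'\overline G$ are macroscopic, so (R3)
gives $\nu_{F_0,0}(\overline G)=\nu(\overline G)$. Since $\nu$ is translation
invariant, $\nu(\overline G)=\nu(G)$. Thus $|\nu(G)|\le C'/m$ for every large
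$m$, and $\nu(G)=0$. \qed

\medskip
The only properties of the disorder used here are that it is a translation
invariant product measure, and that its densities are continuous and positive.
Theorem \ref{T-SEP} therefore also holds in the setting of Theorem
\ref{T-GEN}.

\section{The Structure of the Overlaps\label{S-CON}}

\subsection{The Sum Rules}

Let $f$ be a macroscopic function of $n\ge2$ replicas. The conditional
expectation $\E[f|\xi,\si^1]$ is translation invariant. Let $\hat f$ be a
macroscopic version of it, and define
\begin{equation}
\nu(G)=\E\Big[(f-\hat f)\Big(\sum_{a=2}^nG_{1a}-n\,G_{1,n+1}\Big)\Big].
\label{DEFECT}
\end{equation}
This signed measure is translation invariant. Its total variation measure is
bounded by a multiple of the law of $(\xi,\si^1,\si^2)$. Its density is
therefore bounded and invariant, and has a macroscopic version. So $\nu$ has
the form (\ref{NU}), with $g'=0$.

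We check (\ref{HYP}). By the definition of $\hat f$ we have
$\E[(f-\hat f)U(\xi,\si^1)]=0$ for every bounded $U$. This gives $\nu(U)=0$.

If $U$ does not depend on the field $\xi_0$ at the origin, the same relation
gives $\E_{\{0\},u}[(f-\hat f)U]=0$ for almost every $u$, and so for all $u$.
Differentiate by (\ref{DER}), multiply by a bounded $\phi(u)$, and integrate
over the law of $\xi_0$. The result is
\begin{equation}
\E\Big[(f-\hat f)\,\phi(\xi_0)\,U(\xi,\si^1)
\Big(\sum_{a=1}^n\si_0^a-n\,\si_0^{n+1}\Big)\Big]=0 .
\end{equation}
The term $a=1$ vanishes by itself. The products $\phi U$ determine measures on
$(\xi,\si)$, so $\nu(U\tau_0)=0$ for all bounded $U$. By Theorem \ref{T-SEP},
\begin{equation}
\nu(G)=0\qquad\text{for every bounded Borel }G .
\label{ZERO}
\end{equation}
By Lemma \ref{L-ONE}, $\hat f$ is the constant $\E f$. Then (\ref{ZERO}) is
exactly (\ref{GG}), which proves Theorem \ref{T-MAIN}(a).

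\subsection{Ultrametricity}

We use the following known result. The ultrametricity is Panchenko's theorem
\cite{Pan13}. The other conclusions, and the reduction of arrays to random
measures on a Hilbert space, are in Chapters 1 and 2 of \cite{PanBook}.
\begin{quote}
Let $(T_{ab})_{a,b\ge1}$ be a bounded, symmetric, positive semidefinite random
array whose law is invariant under finite permutations of the indices. Suppose
that (\ref{GG}) holds whenever $f$ is a bounded Borel function of
$(T_{ab})_{a<b\le n}$ and $G_{ab}$ is a bounded Borel function of $T_{ab}$.
Then almost surely $T_{12}\ge0$ and $T_{23}\ge\min(T_{12},T_{13})$. The law of
the off-diagonal array is determined by the law of $T_{12}$, and is that of
the corresponding Ruelle cascade.
\end{quote}
The arrays $q^A$, and their finite sums, are limits of Gram matrices. By part
(a) they satisfy all these hypotheses. Taking $A=\si_0$ proves Theorem
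\ref{T-MAIN}(b).

\subsection{Overlap Equivalence}

Let $A$ and $A'$ be bounded and local. The arrays $q^A$, $q^{A'}$ and
$q^A+q^{A'}$ are all ultrametric. Suppose that $q^A_{12}<q^A_{13}$ and
$q^{A'}_{12}>q^{A'}_{13}$. Then $q^A_{23}=q^A_{12}$ and
$q^{A'}_{23}=q^{A'}_{13}$. The sum at $(2,3)$ would be strictly smaller than
at both $(1,2)$ and $(1,3)$, which has probability zero. The same holds with
$A$ and $A'$ exchanged.

By (\ref{GG}) with $n=2$, the joint law of the overlaps of the pairs $(1,2)$
and $(1,3)$ dominates one half of the product of its two marginals. Let
$\Delta$ denote the difference between two independent copies of the overlaps
of a pair. We conclude that
\begin{equation}
\Delta q^A\,\Delta q^{A'}\ge0\qquad\text{almost surely.}
\label{SYNC}
\end{equation}

Let $c_{ab}$ be the spatial average of $A_x(\xi,\si^a)\si^b_x$, and put
$c=c_{12}+c_{21}$. The overlap of $A+t\si_0$ is $q^A_{12}+tc+t^2q_{12}$. Apply
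(\ref{SYNC}) to $A+t\si_0$ and $A+t'\si_0$, for all rational $t,t'$. It shows
that the polynomial $\Delta q^A+t\,\Delta c+t^2\Delta q$ does not change sign.
Hence
\begin{equation}
(\Delta c)^2\le4\,\Delta q^A\,\Delta q\le8\sup|A|^2\,|\Delta q| .
\end{equation}
By continuity the outer inequality holds for any two points in the support of
$(q_{12},c)$. So $c$ is almost surely a function of $q_{12}$.

Now let $g_0$ be a symmetric macroscopic function of two replicas, and put
$g=g_0-\E[g_0|q_{12}]$. Translation invariance and symmetry give
\begin{equation}
\E[g\,A(\xi,\si^1)\,\si^2_0]=\E[g\,c_{12}]=\tfrac12\E[g\,c]=0 .
\end{equation}
By Lemma \ref{L-ONE} the spatial average of $A(\xi,\si^1)$ is constant, so
also $\E[g\,A(\xi,\si^1)]=\E[g]\,\E[A]=0$. Bounded local functions determine
measures. Thus (\ref{HYP}) holds with $g'=0$, and Theorem \ref{T-SEP} gives
$g=0$ almost surely.

This proves that $g_0$ is a function of $q_{12}$. For $g_0=q^A_{12}$ the
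function can be taken nondecreasing, by (\ref{SYNC}) with $A'=\si_0$. Theorem
\ref{T-MAIN}(c) follows.

\subsection{The Thermodynamic Limit}

Let $\PP$ and $\PP'$ be two metastates, and take $g=g'=1$ in (\ref{NU}). By
Lemma \ref{L-ONE}, $\nu(U)=0$ for all bounded $U(\xi,\si)$. If $U$ does not
depend on $\xi_0$, it follows that $\E_{\{0\},u}U=\E'_{\{0\},u}U$ for all $u$.
Differentiating and integrating as before gives
\begin{equation}
\nu\big(\phi(\xi_0)\,U\,(\si_0-\tau_0)\big)=0 .
\end{equation}
The term with $\si_0$ vanishes by itself, so (\ref{HYP}) holds and $\nu=0$.
The law of $(\xi,\si^1,\si^2)$ is therefore unique. By part (b), so is the law
of the whole overlap array.

For fixed $\Lambda$, the upper limit in (\ref{LIM}) is attained along a
sequence of tori that converges to some metastate. In that metastate it is at
most $C\,\E|q^\Lambda_{12}-q_{12}|$, with $C$ depending only on $\Phi$. This
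quantity depends only on the law of two replicas, so it is the same for all
metastates. It tends to zero as $\Lambda$ grows, by the ergodic theorem. This
completes the proof of Theorem \ref{T-MAIN}. \qed

\subsection{Other Distributions of the Disorder}

In the setting of Theorem \ref{T-GEN}, Lemma \ref{L-ONE} is not available, but
the derivation of (\ref{ZERO}) did not use it. We first recover the
single-replica equivalence of Newman, Read and Stein \cite{NRS}.

Let $\psi$ be a macroscopic function of one replica. Put
$\psi_a=\psi(\xi,\si^a)$ and $\hat\psi=\E[\psi_2|\xi,\si^1]$. Take $n=2$,
$f=\psi_2$ and $G=\psi(\xi,\tau)$ in (\ref{ZERO}). By exchangeability,
\begin{equation}
0=\E[(\psi_2-\hat\psi)(\psi_2-2\psi_3)]=\E[(\psi_1-\hat\psi)^2].
\end{equation}
Hence $\E[(\psi_1-\psi_2)^2]=2\E[\psi_1(\psi_1-\hat\psi)]=0$. All the replicas
thus have the same macroscopic single-replica properties.

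Let ${\cal I}$ be the $\sigma$-field generated by these properties.
Conditionally on ${\cal I}$ the replicas remain exchangeable, and
$\hat f=\E[f|{\cal I}]$. Multiplying $f$ in (\ref{ZERO}) by arbitrary bounded
${\cal I}$-measurable functions gives (\ref{GG}) with every expectation
conditioned on ${\cal I}$. We apply this to a countable determining family of
continuous functions of the overlaps $q^A$. Almost every conditional law of
$q^A$ then satisfies the hypotheses of Panchenko's theorem, and so is
ultrametric. This proves Theorem \ref{T-GEN}. \qed

\section{Conclusions}

For the EA model in a Gaussian random field, the intermediate scenario of
\cite{MPRRZ} does not occur. There is one function $P(q)$, common to all
translation covariant metastates. It determines the joint law of the overlaps
through the mean field construction, and the link overlap and all other
generalized overlaps carry no further information. The Ghirlanda-Guerra
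identities pass to weak limits, so every limit of the overlap array as
$r\to0$, taken after the volume and the window, is also a Ruelle cascade.

Three questions remain open here.
\begin{itemize}
\item We have not shown that $P(q)$ is nontrivial for any $d$, $\beta$ and
$r$. The theorem fixes the form of replica symmetry breaking wherever it is
present.
\item We have not proved that the overlap of the whole torus has the same law
as the overlap in a large window.
\item Lemma \ref{L-VAC} varies the local fields. The proof therefore does not
cover a field that is exactly zero or exactly uniform.
\end{itemize}

\end{document}
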